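\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newenvironment{prf}{\noindent{\it Proof\/}:}{$\;\square$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[S-duality of the class $\mathcal S$ index]
{S-duality and exceptional symmetry of the superconformal index in class $\mathcal S$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct the three-parameter superconformal index of the class $\mathcal S$ theories of type $A_{N-1}$, for all $N$, as a formal series. We show that it obeys the gluing rules of a topological field theory and the Argyres--Seiberg--Gaiotto dualities. This proves the conjectures of Gadde, Rastelli, Razamat and Yan on the $E_6$ theory, and gives the $E_6$, $E_7$, $E_8$ Weyl symmetry of the Minahan--Nemeschansky indices in every rank.
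\end{abstract}
\maketitle

\section{Introduction}
The superconformal index \cite{KMMR,Ro} is a generating series attached to a four-dimensional superconformal field theory. With $\mathcal N=2$ supersymmetry it depends on three parameters $p,q,t=s^2$ and on fugacities, the coordinates on a maximal torus of the flavor group. If the theory has a Lagrangian, the index is an integral \cite{DO} of elliptic gamma functions
\[
\Gamma(z)=\prod_{j,k\geq0}\frac{1-p^{j+1}q^{k+1}/z}{1-p^jq^kz}.
\]
For quivers with special unitary gauge groups there are two building blocks. A bifundamental hypermultiplet contributes
\[
H(x,y)=\prod_{i,j}\Gamma(sx_i/y_j)\,\Gamma(sy_j/x_i),
\]
where the tuples $x,y$ may have different lengths. A gauge group $SU(\ell)$ contributes the integration
\[
\int_d f\,[dx]=\frac1{\ell!}\Bigl(\frac{\kappa}{\Gamma(t)}\Bigr)^{\ell-1}
\mathrm{CT}_d\,\frac{f(x_1,\dots,x_\ell)}{\prod_{i\neq j}\Gamma(x_i/x_j)\Gamma(tx_i/x_j)},
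\]
with $\kappa=(p;p)_\infty(q;q)_\infty$. Here $\mathrm{CT}_d$ means that we impose $x_1\cdots x_\ell=d$ and take the constant term in $x_1,\dots,x_{\ell-1}$.

Gaiotto \cite{G} associated a theory, said to be of class $\mathcal S$, to each $N\geq2$ and each surface with punctures labeled by partitions of $N$. Different decompositions of the surface give different, ``S-dual'', descriptions of one theory. Most of these theories have no $\mathcal N=2$ Lagrangian, and their indices are defined only through the dualities. For example, if $N=3$, the index $T$ of the sphere with three full punctures is defined by the Argyres--Seiberg duality \cite{AS}, which is the integral equation
\begin{multline}\label{e-AS}
\int_{w_1x_1x_2x_3}H(u,x)H(y^{-1},u)\,[du]\\
=\int_{w_1w_2}H(z,w_1)\,T\bigl(x,y,(z_1,z_2,1)\bigr)\,[dz].
\end{multline}
Here $x,y,u$ are triples, $z$ is a pair and $w_1w_2\prod x_iy_i=1$. Gadde, Rastelli, Razamat and Yan \cite{GRRY1} solved \eqref{e-AS} with the inversion formula of \cite{SW}. They conjectured that $T$ is symmetric in its three arguments and invariant under the Weyl group of $E_6$, and that
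\begin{equation}\label{e-cross}
\int T(x,y,u)\,T(u^{-1},z,v)\,[du]
\end{equation}
is symmetric in $x,y,z,v$. They checked these properties to low order.

The general expectation is that the index is a two-dimensional topological field theory \cite{GPRR}. For $N=2$ this amounts to an integral transformation proved by van de Bult \cite{vdB}. For general $N$, a formula in terms of Macdonald polynomials was conjectured at $p=0$ in \cite{GRRY2}. Assuming S-duality, Gaiotto, Rastelli and Razamat \cite{GRR} argued that for $p\neq0$ these polynomials must be replaced by eigenfunctions of the elliptic Ruijsenaars operators.

In genus zero, two limits are understood through representation theory: the limit $p=q=0$ by the work of Braverman, Finkelberg and Nakajima \cite{BFN}, and the limit $t=q$ by the work of Arakawa \cite{A}. With all three parameters, the eigenfunctions were constructed by Langmann, Noumi and Shiraishi \cite{LNS}. Rains and Rosengren \cite{RR} proved that the integral operators with kernel $H$ commute with each other. This is the duality which exchanges two simple punctures, and both of its sides are Lagrangian. As far as we know, the conjectures on the three-parameter index of the non-Lagrangian theories have remained open, already for $N=3$.

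We prove them here for all $N$. One step resembles the construction of the qKZB heat operator by Felder and Varchenko \cite{FV}. They take a kernel which obeys elliptic difference equations in each of its two arguments, and contract it with a bilinear form across which the difference operators can be moved. The resulting integral operator sends solutions to solutions. Their phase function is, up to a shift of the argument, the factor $\Gamma(sz)\Gamma(s/z)$ of $H$. Their operator changes the elliptic modulus. Ours keep the modulus and change the type of a puncture. The main points are that the operators we need are injective and do not depend on $N$. Because of this, an evident symmetry of free hypermultiplets can be transported to theories which have no Lagrangian.

Several ideas are borrowed. Closing punctures by specializing fugacities to geometric progressions is the prescription of \cite{GRRY2,GR,GRR}. Restricting one integral operator to obtain a chain of operators in fewer variables is the method of Kuznetsov, Mangazeev and Sklyanin for Jack polynomials \cite{KMS}. Reading off enhanced symmetries from a dual linear quiver is a standard physical argument, see \cite{AS,CD}.

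Section \ref{s-2} treats the eigenfunctions. In Section \ref{s-3} we define the index of a punctured surface and prove the dualities. In particular we show that \eqref{e-AS} and its analogues for $N>3$ have a unique solution, which has the predicted permutation and crossing symmetries. In Section \ref{s-4} we prove that the genus zero index is invariant under the Weyl group predicted by the star-shaped quivers of \cite{BTX}, and we deduce the exceptional symmetries. Throughout, indices are formal series. Their convergence at numerical values of $p$ is not discussed.

\section{Eigenfunctions of the Ruijsenaars operators}\label{s-2}

\subsection{Notation}
Fix $N\geq2$. We write $\theta(z)=(z;p)_\infty(p/z;p)_\infty$ and $\Gamma(az^{\pm1})=\Gamma(az)\Gamma(a/z)$. Then $\Gamma(qz)=\theta(z)\Gamma(z)$, and
\[
\frac1{\Gamma(z^{\pm1})}=\theta(z)\,(1/z;q)_\infty(qz;q)_\infty .
\]
Let $R$ be the ring of Laurent polynomials over $\Z$ in the fugacities at hand, modulo the monomial relations imposed on them. We work in
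\[
\cF=(R\otimes\Q)((s))((q))[[p]].
\]
A family in $\cF$ is {\em bounded} if for each $k$ there is an $n_k$ such that the coefficient of $p^k$ in every member lies in $(qs)^{-n_k}R[[q,s]]$. Products of bounded families are bounded. The inverses of the members of a bounded family form a bounded family, provided their values at $p=0$ are units of $R[[q,s]]$. If $(f_\lambda)$ is bounded and $m_\lambda\to\infty$, then $\sum s^{m_\lambda}f_\lambda$ converges in $\cF$. Such a sum may be multiplied by an element of $\cF$ and integrated term by term.

\subsection{The difference equations}
Let $\cP$ be the space of symmetric Laurent polynomials in $x_1,\dots,x_N$ over $\Q(q,s)$. The Ruijsenaars operators are
\[
D_r=\sum_{|I|=r}A_I(x)\,\tau_I,\qquad
A_I(x)=\prod_{i\in I,\,k\notin I}\frac{\theta(tx_i/x_k)}{\theta(x_i/x_k)},
\qquad 1\leq r\leq N,
\]
where $\tau_I$ multiplies $x_i$ by $q$ for $i\in I$. They commute \cite{R1}. Write $D_r=\sum_j p^jD_{r,j}$.

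For $\lambda=(\lambda_1\geq\dots\geq\lambda_N)\in\Z^N$ put $|\lambda|=\sum\lambda_i$ and $\sigma_r(\lambda)=\lambda_{N-r+1}+\dots+\lambda_N$. The Macdonald polynomials $P_\lambda$ \cite[Ch.~VI]{M} form a basis of $\cP$. They are unitriangular in the monomial symmetric functions $m_\mu$ for the dominance order, with coefficients in $\Z[[q,t]]$, and reduce to Schur functions at $q=t=0$. The eigenvalue of $D_{r,0}$ on $P_\lambda$ is
\begin{equation}\label{e-ev}
\varepsilon_r(\lambda)=t^{-r(r-1)/2}e_r(q^{\lambda_1}t^{N-1},\dots,q^{\lambda_N})
\in q^{\sigma_r(\lambda)}\bigl(1+t\Z[q,t]\bigr).
\end{equation}
Let $\gamma=(1,0,\dots,0,-1)$. The eigenfunctions in the next lemma are those of \cite{LNS}, up to normalization. We repeat their construction because we need a bound which is uniform in $\lambda$.

\begin{lemma}\label{l-psi}
The $D_r$ have a joint eigenfunction $\psi_\lambda=\sum_kp^k\psi_{\lambda,k}$ in $\cP[[p]]$ such that $\psi_{\lambda,0}=P_\lambda$ and, for $k>0$, $\psi_{\lambda,k}$ is a combination of the $P_\mu$ with $\lambda\neq\mu\leq\lambda+k\gamma$. Every joint eigenfunction in $\cP[[p]]$ with the same eigenvalues is a scalar multiple of $\psi_\lambda$. The family $(\psi_\lambda)$ is bounded.
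\end{lemma}

\begin{prf}
The ratio $\theta(tz)/\theta(z)$ is $(1-tz)/(1-z)$ times a series whose $p^j$ coefficient is a combination of $z^{-j},\dots,z^j$ over $t^{-j}\Z[t]$. Writing $D_{r,j}m_\nu$ as an antisymmetric Laurent polynomial divided by the Vandermonde determinant, we get
\begin{equation}\label{e-Dj}
D_{r,j}m_\nu\in\sum_{\mu\leq\nu+j\gamma}q^{\sigma_r(\nu)}t^{-j}\,\Z[q,t]\,m_\mu .
\end{equation}
If the eigenvalue is $\varepsilon_r(\lambda)+\sum_{j>0}p^j\varepsilon_{r,j}$, the equation at order $p^k$ is
\[
\bigl(D_{r,0}-\varepsilon_r(\lambda)\bigr)\psi_{\lambda,k}=U_r,\qquad
U_r=\sum_{j=1}^k(\varepsilon_{r,j}-D_{r,j})\psi_{\lambda,k-j}.
\]
Its $P_\lambda$ component determines $\varepsilon_{r,k}$. For $\mu\neq\lambda$ choose $r$ with $\sigma_r(\mu)\neq\sigma_r(\lambda)$. Then its $P_\mu$ component determines that of $\psi_{\lambda,k}$. The equations for the other $r$ follow, since commutativity gives $(D_{r,0}-\varepsilon_r(\lambda))U_{r'}=(D_{r',0}-\varepsilon_{r'}(\lambda))U_r$.

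By \eqref{e-ev}, $q^{\sigma_r(\lambda)}/(\varepsilon_r(\mu)-\varepsilon_r(\lambda))\in\Z[[q,t]]$ for the chosen $r$. Also $\sigma_r(\nu)\geq\sigma_r(\lambda)-k$ if $\nu\leq\lambda+k\gamma$. Induction on $k$ with \eqref{e-Dj} now gives the condition $\mu\leq\lambda+k\gamma$. It also shows that $q^{-\sigma_r(\lambda)}\varepsilon_{r,k}$ and the coefficients of $\psi_{\lambda,k}$ lie in $(qt)^{-n_k}\Z[[q,t]]$, with $n_k$ independent of $\lambda$.

Given another eigenfunction with the same eigenvalues, subtract a multiple of $\psi_\lambda$ to remove its $P_\lambda$ component. The lowest coefficient of the difference is proportional to $P_\lambda$, so the difference is zero.
\end{prf}

The function $\psi_\lambda$ is homogeneous of degree $|\lambda|$. It is multiplied by $x_1\cdots x_N$ when $(1,\dots,1)$ is added to $\lambda$.

\subsection{Punctures}
A {\em puncture} $(\Lambda,b)$ is a sequence $\Lambda=(\Lambda_1,\dots,\Lambda_\ell)$ of nonnegative integers with sum $N$, together with fugacities $b_1,\dots,b_\ell$. It defines the $N$-tuple $y(\Lambda,b)$ made of the strings
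\[
b_as^{\Lambda_a-1},\ b_as^{\Lambda_a-3},\ \dots,\ b_as^{1-\Lambda_a},\qquad a=1,\dots,\ell .
\]
Its wave function is $\Psi_\lambda(\Lambda,b)=K_\Lambda(b)\,\psi_\lambda(y(\Lambda,b))$, where
\begin{equation}\label{e-K}
K_\Lambda(b)=\frac1{\Gamma(t)}\prod_{a,c=1}^\ell\ \prod_{r=0}^{\min(\Lambda_a,\Lambda_c)-1}
\Gamma(s^{\Lambda_a+\Lambda_c-2r}b_a/b_c).
\end{equation}
Zero parts and the order of the pairs $(\Lambda_a,b_a)$ play no role. The puncture is {\em full} if $\Lambda=(1^N)$, and then we write $\Psi_\lambda(b)$. The {\em simple} puncture with fugacity $w$ is $((N-1,1),(1,w))$.

For $0\leq k\leq N$, $m=N-k$ and $z=(z_1,\dots,z_k)$, put
\begin{multline}\label{e-hook}
\Psi^{(k)}_\lambda(z)=\frac{\prod_{r=1}^m\Gamma(t^r)}{\Gamma(t)}
\prod_i\Gamma(s^{m+1}z_i^{\pm1})\prod_{i,j}\Gamma(tz_i/z_j)\\
\times\psi_\lambda(s^{m-1},\dots,s^{1-m},z).
\end{multline}
For $k<N$ this is the wave function of the hook $((m,1^k),(1,z))$. Thus $\Psi_\lambda^{(1)}$ belongs to the simple puncture. For $k=N$ we have $\Psi^{(N)}_\lambda(z)=H(z,1)\Psi_\lambda(z)$. We set $C_\lambda=\Psi^{(0)}_\lambda$.

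The sum of the $j$ largest exponents of $s$ in $y(\Lambda,b)$ is
\[
h_\Lambda(j)=\max\Bigl\{\sum_aj_a(\Lambda_a-j_a)\ :\ j_a\in\{0,\dots,\Lambda_a\},\ \sum_aj_a=j\Bigr\},
\]
and $h_\Lambda(j)=h_\Lambda(N-j)$. Put $\langle\lambda,\Lambda\rangle=\sum_{j<N}(\lambda_j-\lambda_{j+1})h_\Lambda(j)$. By Lemma \ref{l-psi}, each monomial $x^\mu$ occurring in $\psi_{\lambda,k}$ obeys
\begin{equation}\label{e-ord}
\mathrm{ord}_s\,y(\Lambda,b)^\mu\geq-\langle\lambda,\Lambda\rangle-2k(N-1).
\end{equation}
Hence the family $s^{\langle\lambda,\Lambda\rangle}\Psi_\lambda(\Lambda,b)$ is bounded. For $\Lambda=(N)$ and $k=0$, equality holds in \eqref{e-ord} for exactly one monomial, whose coefficient is $1$. So $s^{-\langle\lambda,(N)\rangle}C_\lambda^{-1}$ is bounded too.

\section{The index of a punctured surface}\label{s-3}

\subsection{The bilinear form}
Let $Q_\lambda=\int_d\Psi_\lambda(x)\Psi_\lambda(x^{-1})[dx]$. By homogeneity it does not depend on $d$.

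\begin{lemma}\label{l-orth}
The families $Q_\lambda$ and $Q_\lambda^{-1}$ are bounded, and
\[
\int_d\Psi_\lambda(x)\Psi_\mu(x^{-1})[dx]=0\qquad\text{if }\lambda-\mu\notin\Z(1,\dots,1).
\]
If $f\in\cF$ is symmetric in $x$ and $\int_df\,\Psi_\lambda[dx]=0$ for all $\lambda$, then $f$ vanishes on $x_1\cdots x_N=d$.
\end{lemma}

\begin{prf}
The integral is $(\kappa\Gamma(t))^{N-1}/N!$ times the constant term of $\psi_\lambda(x)\psi_\mu(x^{-1})\Delta$, with $\Delta=\prod_{i\neq j}\Gamma(tx_i/x_j)/\Gamma(x_i/x_j)$. By the Weyl integration formula $Q_\lambda$ is bounded, and at $p=0$ it is congruent to $1$ modulo $(q,s)$.

For orthogonality, homogeneity reduces us to the case $|\lambda|=|\mu|$. We have $\tau_I^{-1}(A_I\Delta)=A_I(x^{-1})\Delta$. For numerical $|t|<|q|<1$ the shift of the contour by $\tau_I$ meets no poles of $A_I\Delta$. So $D_r$ is symmetric on Laurent polynomials, and hence order by order in $p$. This proves orthogonality.

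For the last claim, the lowest coefficient in $p$ of $f$, multiplied by the weight, is symmetric and has zero constant term against every $P_\lambda$. So it vanishes.
\end{prf}

\subsection{The index}
Consider a genus $g$ and punctures $(\Lambda^i,b^i)$, $i=1,\dots,n$, with $\prod_{i,a}(b_a^i)^{\Lambda_a^i}=1$. We call these data {\em admissible} if
\begin{equation}\label{e-adm}
\delta(j)=(2g-2+n)\,j(N-j)-\sum_{i=1}^nh_{\Lambda^i}(j)>0,\qquad 0<j<N .
\end{equation}
This holds, for example, if all punctures are full and $2g-2+n>0$. Following the form proposed in \cite{GRRY2,GRR}, we define the index by
\begin{equation}\label{e-index}
I_g=\sum_\lambda Q_\lambda^{\,g-1}\,C_\lambda^{\,2-2g-n}\prod_{i=1}^n\Psi_\lambda(\Lambda^i,b^i).
\end{equation}
The sum is over $\lambda$ modulo $\Z(1,\dots,1)$. Among the arguments of $I_g$, a full or simple puncture is denoted by its fugacities.

\begin{proposition}\label{p-glue}
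For admissible data, \eqref{e-index} converges to a series with integer coefficients, symmetric under permutations of the punctures. Whenever the data in the integrands are admissible,
\begin{align*}
\int_d I_g(\dots,x)\,I_{g'}(x^{-1},\dots)\,[dx]&=I_{g+g'}(\dots,\dots),\\
\int_1 I_g(\dots,x,x^{-1})\,[dx]&=I_{g+1}(\dots).
\end{align*}
Here $d$ is fixed by the relation on the fugacities of the first surface.
\end{proposition}

\begin{prf}
The terms of \eqref{e-index} are $s^{\sum_j(\lambda_j-\lambda_{j+1})\delta(j)}$ times a bounded family. The two formulas follow from Lemma \ref{l-orth}.
\end{prf}

\subsection{The dualities}
The gluing rules use nothing about $C_\lambda$ except its order in $s$. The substance lies in the comparison of \eqref{e-index} with gauge theory.

For a puncture $(\Lambda,b)$ with $\ell$ parts, all positive, put
\[
\Lambda'=(\Lambda_1-1,\dots,\Lambda_\ell-1,1^\ell),
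\]
and let $b^\circ$ be the tuple of those $b_a$ for which $\Lambda_a=1$.

\begin{thm}\label{t-1}
{\rm(i)} The sphere with two full punctures and one simple puncture is the bifundamental hypermultiplet:
\[
I_0(x^{-1},y,w)=H(x,y),\qquad w=\textstyle\prod_i x_i/y_i .
\]
{\rm(ii)} For every $\lambda$, with $x=(x_1,\dots,x_\ell)$,
\begin{equation}\label{e-coll}
\frac{\Psi^{(1)}_\lambda(w)\,\Psi_\lambda(\Lambda,b)}{C_\lambda}
=\int_{wb_1\cdots b_\ell}H(x,b^\circ)\,\Psi_\lambda(\Lambda',(b,x))\,[dx].
\end{equation}
{\rm(iii)} We have
\[
I_g\bigl(w,(\Lambda,b),\dots\bigr)=\int_{wb_1\cdots b_\ell}H(x,b^\circ)\,
I_g\bigl((\Lambda',(b,x)),\dots\bigr)\,[dx]
\]
whenever the data on the right are admissible. In that case the data on the left are admissible as well.
\end{thm}

We postpone the proof to \ref{ss-proof1}. The step $\Lambda\mapsto\Lambda'$ lowers the largest part by one until the puncture is full, and it sends a full puncture to a full puncture. This gives:

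\begin{corollary}\label{c-quiver}
Let $\Lambda$, $\Xi$ be partitions of $N$. The sphere with punctures of types $\Lambda$, $\Xi$ and with $m\geq\Lambda_1+\Xi_1-1$ simple punctures is admissible. Its index is the integral over $m-1$ special unitary groups obtained by applying {\rm(iii)} $m-1$ times and then {\rm(i)}.
\end{corollary}

In this integral the $k$th group on the side of $\Lambda$ is $SU(\sum_a\min(\Lambda_a,k))$, and each part $\Lambda_a=k$ gives it a fundamental hypermultiplet. It is the Lagrangian index of the linear quiver attached to these punctures in \cite{G}.

We turn to the sphere with three full punctures. For $f$ symmetric in $\ell$ variables, possibly depending on other fugacities, define
\[
(S_\ell f)(z_1,\dots,z_{\ell-1};w)=\int_{wz_1\cdots z_{\ell-1}}H(x,z)f(x)\,[dx].
\]
The {\em tail operator} $\cT_k=S_2S_3\cdots S_k$ turns a symmetric function of $k$ variables into a function of $w_1,\dots,w_k$. Here $S_\ell$ creates the variable $w_\ell$, and the last remaining variable is called $w_1$. We set $\cT_0=\cT_1=1$. These operators do not depend on $N$, and they commute with rescaling all their variables by a common factor.

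For hooks, \eqref{e-coll} reads $S_{k+1}\Psi_\lambda^{(k+1)}=\Psi^{(1)}_\lambda(w)\Psi^{(k)}_\lambda(z)/C_\lambda$, for $k<N$. Therefore
\begin{equation}\label{e-sep}
\cT_k\Psi_\lambda^{(k)}=C_\lambda^{1-k}\prod_{j=1}^k\Psi^{(1)}_\lambda(w_j),\qquad 0\leq k\leq N .
\end{equation}

The quiver with gauge group $SU(N)^{N-2}$ and $N$ flavors at each end has the index
\[
L(x,y;w)=\int\prod_{j=1}^{N-1}H(u^j,u^{j-1})\,[du^1]\cdots[du^{N-2}].
\]
Here $u^0=x$, $u^{N-1}=y^{-1}$ and $\prod_iu_i^j=w_1\cdots w_j\prod_ix_i$ for all $j$. Gaiotto's duality is the equation
\begin{equation}\label{e-TN}
\cT_{N-1}T=L
\end{equation}
for a series $T(x,y,(z,1))$, symmetric in $z=(z_1,\dots,z_{N-1})$ and defined on $\prod x_i\prod y_i\prod z_i=1$. The operator acts on $z$. For $N=3$ this is \eqref{e-AS}.

\begin{thm}\label{t-2}
Equation \eqref{e-TN} has exactly one solution in $\cF$, namely $T=I_0(x,y,(z,1))$. It contains no negative powers of $q$ and is symmetric in $p$ and $q$.
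\end{thm}

The proof is in \ref{ss-proof2}. Rescaling the three tuples by factors with product $1$ does not change $I_0$, so the normalization $z_N=1$ is no restriction. Proposition \ref{p-glue} now gives:

\begin{corollary}\label{c-cross}
For every $N$, the solution $T$ is symmetric in its three arguments, and \eqref{e-cross} is symmetric in $x,y,z,v$. The result of gluing copies of $T$ along a pants decomposition of a surface does not depend on the decomposition.
\end{corollary}

\subsection{Proof of Theorem \ref{t-1}}\label{ss-proof1}
For $\ell$-tuples $\alpha,\beta$ and a symmetric Laurent polynomial $f$ in $\ell$ variables, put
\[
J_\ell(f;\alpha,\beta,d)=\frac{\kappa^{\ell-1}}{\ell!}\,\mathrm{CT}_d\,
\frac{f(x)\prod_{i,j}\Gamma(\alpha_jx_i)\Gamma(\beta_j/x_i)}
{\prod_{i\neq j}\Gamma(x_i/x_j)\prod_{i,j}\Gamma(\alpha_i\beta_j)} .
\]
For $|\alpha_j|,|\beta_j|<1$ and $|d|=1$ this is an integral over the unit torus. Write
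\[
J_\ell=\frac{(AB;q)_\infty}{(Ad;q)_\infty(B/d;q)_\infty}\,\tilde J_\ell,
\qquad A=\prod_j\alpha_j,\quad B=\prod_j\beta_j .
\]
Gustafson's $SU(\ell)$ generalization of the Askey--Wilson integral \cite{Gu} states that
\begin{equation}\label{e-Gu}
\tilde J_\ell(1;\alpha,\beta,d)=1\qquad\text{at }p=0 .
\end{equation}
It is usually written for $d=1$; the general case follows by rescaling $x$.

\begin{lemma}\label{l-pinch}
Each coefficient of the expansion of $\tilde J_\ell(f)$ in $p$ is a Laurent polynomial in $\alpha,\beta,d$, rational in $q$, divided by some $(AB;q)_n$. If $\ell\geq2$ and $\alpha_i\beta_j=1$, then
\[
\tilde J_\ell(f;\alpha,\beta,d)=\tilde J_{\ell-1}\bigl(f(\beta_j,\cdot\,);\,\alpha\setminus\alpha_i,\,\beta\setminus\beta_j,\,d/\beta_j\bigr).
\]
\end{lemma}

\begin{prf}
By symmetry take $i=j=1$. Note that $AB$, $Ad$ and $B/d$ are the same on both sides.

First let $p=0$. Since $x_1\cdots x_\ell=d$, we may assume that $f$ is a polynomial, say of degree at most $n$ in each variable. For $m\in\Z_{\geq0}^\ell$ put $f_m=\prod_{i,j}(\alpha_jx_i;q)_{m_j}$. At the point $x_i=q^{-m'_i}/\alpha_i$ it vanishes unless $m_j\leq m'_j$ for all $j$, and it is nonzero for $m=m'$. So the $f_m$ are linearly independent. By a dimension count, $f$ is a combination of those with $|m|\leq n$. The coefficients are rational in $q,\alpha$, with poles in $\alpha$ only on hyperplanes $\alpha_i=0$ and $\alpha_i=q^k\alpha_j$.

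Replacing $\alpha_j$ by $q^{m_j}\alpha_j$ in \eqref{e-Gu} gives
\begin{equation}\label{e-fm}
\tilde J_\ell(f_m)=\frac{(Ad;q)_{|m|}}{(AB;q)_{|m|}}\prod_{j,k}(\alpha_j\beta_k;q)_{m_j}.
\end{equation}
So $(AB;q)_n\tilde J_\ell(f)$ is rational, with poles at most on those hyperplanes. It is holomorphic on the unit polydisc, which meets all of them. Hence it is a polynomial.

Now let $\alpha_1\beta_1=1$ and $f=f_m$. If $m_1>0$, both sides of the claimed identity vanish. If $m_1=0$, then $f_m(\beta_1,\cdot\,)$ is $\prod_j(\alpha_j\beta_1;q)_{m_j}$ times the corresponding polynomial in $\ell-1$ variables. The identity then follows from \eqref{e-fm}.

For general $p$ write $\Gamma(z)=\Gamma_+(z)/(z;q)_\infty$. Then $\Gamma_+(z)$ is a unit of $\Q(q)[z^{\pm1}][[p]]$, and $\Gamma_+(1)=1/(p;p)_\infty$. The series $\tilde J_\ell(f)$ is obtained by applying the $p=0$ functional to $fE_\ell$, where
\[
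E_\ell=(p;p)_\infty^{\ell-1}\,
\frac{\prod_{i,j}\Gamma_+(\alpha_jx_i)\Gamma_+(\beta_j/x_i)}
{\prod_{i\neq j}\Gamma_+(x_i/x_j)\prod_{i,j}\Gamma_+(\alpha_i\beta_j)} .
\]
At $x_1=\beta_1=1/\alpha_1$, all factors involving $x_1$, $\alpha_1$ or $\beta_1$ cancel, except for one $\Gamma_+(1)$ in the numerator. So $E_\ell$ becomes $E_{\ell-1}$, and both claims follow from the case $p=0$.
\end{prf}

Define $(Vf)(y)=J_N(f;s/y,sy,wy_1\cdots y_N)$. Here $AB=t^N$, $Ad=s^Nw$ and $B/d=s^N/w$. By the lemma, $V$ is a factor independent of $y$ times a map $\cP[[p]]\to\cP[w^{\pm1}][[p]]$. The next statement is known in a different normalization, see \cite{R2,RR}.

\begin{lemma}\label{l-comm}
We have $D_rV=VD_r$. Consequently $V\psi_\lambda=\phi_\lambda(w)\psi_\lambda$ for a series $\phi_\lambda(w)$ independent of $y$.
\end{lemma}

\begin{prf}
The kernel of $V$ is a constant times
\[
M(x,y)=H(x,y)\Big/\prod_{i\neq j}\Gamma(x_i/x_j)\Gamma(ty_i/y_j).
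\]
Put $u_i=sx_i/q$, $v_j=1/y_j$, $c=t/q$ and
\[
\Sigma(u,v)=\sum_{|I|=r}\ \prod_{i\in I,\,k\notin I}\frac{\theta(cu_i/u_k)}{\theta(u_k/u_i)}
\prod_{i\in I}\prod_{j=1}^N\frac{\theta(c/(u_iv_j))}{\theta(u_iv_j)} .
\]
The functional equation of $\Gamma$ gives
\[
\sum_{|I|=r}\tau_{I,x}^{-1}\bigl(A_I(x)M\bigr)=\Sigma(u,v)M,\qquad
D_{r,y}M=\Sigma(v,u)M .
\]
Since $\theta(1/z)=-\theta(z)/z$, the sum $\Sigma(u,v)$ is $(-c^N/\prod_i u_iv_i)^r$ times
\[
\sum_{|I|=r}\ \prod_{i\in I,\,k\notin I}\frac{\theta(cu_i/u_k)}{\theta(u_i/u_k)}
\prod_{i\in I}\prod_{j=1}^N\frac{\theta(u_iv_j/c)}{\theta(u_iv_j)} .
\]
This sum is invariant under $u\leftrightarrow v$, by the identity of Kajihara--Noumi \cite{KN} and Ruijsenaars \cite{R2}.

Take numerical $|s|<|q|<1$, small $p$, and generic $y_j,w$ of modulus one. For a Laurent polynomial $f$, it follows that $D_rVf$ is the integral of $f\sum_I\tau_{I,x}^{-1}(A_IM)$ over the torus $|x_i|=|q|^{r/N}$, $\prod x_i=q^rw\prod y_i$. In the $I$th term substitute $x_i\mapsto qx_i$ for $i\in I$. The function $A_IM$ is holomorphic for $|s|<|x_i|<1/|s|$, so the contour can be moved back to the unit torus. This gives $VD_rf$.

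Expanding in $p$ proves the first claim. The second follows from Lemma \ref{l-psi}, applied to the coefficient of each power of $w$ in $\tilde J_N(\psi_\lambda)$.
\end{prf}

Each coefficient in $p$ of the equation $V\psi_\lambda=\phi_\lambda\psi_\lambda$ is a Laurent polynomial in $y$. We may therefore put $y=y(\Lambda,b)$. A string of length $m$ and center $b_a$ contributes
\[
b_as^{m},\dots,b_as^{2-m}\ \text{ to the }\beta_j,\qquad
b_as^{m-2},\dots,b_as^{-m}\ \text{ to the }1/\alpha_i .
\]
The common entries form the string of length $m-1$ with center $b_a$. Let $\Lambda^-=(\Lambda_1-1,\dots,\Lambda_\ell-1)$. Applying Lemma \ref{l-pinch} $N-\ell$ times, we get
\begin{equation}\label{e-red}
\phi_\lambda(w)\,\psi_\lambda(y(\Lambda,b))
=J_\ell\bigl(\psi_\lambda(y(\Lambda^-,b),\cdot\,);\alpha,\beta,wb_1\cdots b_\ell\bigr),
\end{equation}
with $\alpha_a=s^{\Lambda_a}/b_a$ and $\beta_a=s^{\Lambda_a}b_a$. By \eqref{e-K},
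\begin{align*}
K_\Lambda(b)&=K_{\Lambda^-}(b)\prod_{a,c}\Gamma(\alpha_a\beta_c),\\
K_{\Lambda'}(b,x)&=K_{\Lambda^-}(b)\prod_{i,j}\Gamma(tx_i/x_j)
\prod_{a:\,\Lambda_a\geq2}\prod_i\Gamma(\alpha_ax_i)\Gamma(\beta_a/x_i).
\end{align*}
The factors with $\Lambda_a=1$, missing from the last product, form $H(x,b^\circ)$. So multiplying \eqref{e-red} by $\Gamma(t)K_\Lambda(b)$ yields
\[
\Gamma(t)\phi_\lambda(w)\,\Psi_\lambda(\Lambda,b)
=\int_{wb_1\cdots b_\ell}H(x,b^\circ)\,\Psi_\lambda(\Lambda',(b,x))\,[dx].
\]
For $\Lambda=(N)$ and $b=1$ there is no integration left, and we find $\Gamma(t)\phi_\lambda(w)=\Psi^{(1)}_\lambda(w)/C_\lambda$. This proves (ii).

For the simple puncture, $h_{(N-1,1)}(j)=j(N-j)-\min(j,N-j)$. So the data in (i) are admissible. Integrate both sides of (i) against $\Psi_\mu(x)$ over $\prod x_i=w\prod y_i$. The left side gives $\Psi^{(1)}_\mu(w)\Psi_\mu(y)/C_\mu$ by Lemma \ref{l-orth}. The right side gives the same, by (ii) for the full puncture $y$. The last part of Lemma \ref{l-orth} proves (i).

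Part (iii) follows from (ii) term by term. For admissibility we need $h_{\Lambda'}(j)\geq h_\Lambda(j)-\min(j,N-j)$. Given numbers $j_a$ realizing $h_\Lambda(j)$, use $\min(j_a,\Lambda_a-1)$ for $\Lambda'$ and place the remainder in the new parts. This shows $h_{\Lambda'}(j)\geq h_\Lambda(j)-j$, and the symmetry $j\mapsto N-j$ does the rest. $\square$

\subsection{Proof of Theorem \ref{t-2}}\label{ss-proof2}
Order the monomials $p^iq^j$ lexicographically. Every nonzero element of $\cF$ has a lowest one.

\begin{lemma}\label{l-inj}
For $\ell\geq2$, the series $S_\ell f$ has the same lowest monomial $p^iq^j$ as $f$. In particular $S_\ell$ and $\cT_k$ are injective.
\end{lemma}

\begin{prf}
The kernel and the measure are power series in $p,q$. It therefore suffices to prove injectivity at $p=q=0$, on Laurent series in $s$. Adjoin $d^{1/\ell}$, where $d=x_1\cdots x_\ell=wz_1\cdots z_{\ell-1}$, and divide $x$ and $z$ by it. Then $x$ lies in the torus of $SU(\ell)$ and the $z_j$ are free. The operator acts trivially on $d$ and the other fugacities.

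Let $\chi_\nu$ be the irreducible character of highest weight $\nu$. Expand
\[
f\prod_{i\neq j}(1-tx_i/x_j)=\sum_\nu c_\nu\chi_\nu(x^{-1}),\qquad
H(x,z)=\sum_\nu H_\nu(z)\chi_\nu(x),
\]
with $\nu$ taken modulo $(1,\dots,1)$. Then $S_\ell f=(1-t)^{\ell-1}\sum c_\nu H_\nu$. The Cauchy identity gives a sum over pairs of partitions,
\[
H(x,z)=\sum_{\rho,\pi}s^{|\rho|+|\pi|}\chi_\rho(x)\chi_\pi(x^{-1})\,\chi_\rho(z^{-1})\chi_\pi(z).
\]
If the $GL_\ell$ character $\chi_\mu$ occurs in $\chi_\rho(x)\chi_\pi(x^{-1})$, then $-\pi_{\ell+1-i}\leq\mu_i\leq\rho_i$. So $|\rho|+|\pi|\geq\sum|\mu_i|$. Equality holds only when $\rho,\pi$ are the partitions $\mu^+,\mu^-$ formed by the positive and negative entries of $\mu$, and then the multiplicity is one.

Put $\|\nu\|=\min_{c\in\Z}\sum|\nu_i-c|$ and $k=\lfloor\ell/2\rfloor$. The minimum is attained for $\nu_{k+1}\leq c\leq\nu_{\ell-k}$. Hence $H_\nu=s^{\|\nu\|}(\eta_\nu+O(s))$, with
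\[
\eta_\nu=\sum_{c=\nu_{k+1}}^{\nu_{\ell-k}}\chi_{(\nu-c)^+}(z^{-1})\,\chi_{(\nu-c)^-}(z).
\]
Order the monomials in $z^{-1}$ by degree and then lexicographically. The highest monomial of $\eta_\nu$ comes from $c=\nu_{k+1}$, and its exponent is $(\nu_i-\nu_{k+1})_{i\neq k+1}$. This exponent determines $\nu$ modulo $(1,\dots,1)$, so the $\eta_\nu$ are linearly independent.

If $f\neq0$, consider the least order in $s$ among the $c_\nu s^{\|\nu\|}$. The coefficient of this power of $s$ in $\sum c_\nu H_\nu$ is a nontrivial finite combination of the $\eta_\nu$. So $S_\ell f\neq0$.
\end{prf}

By \eqref{e-sep}, $\cT_{N-1}$ maps $I_0(x,y,(z,1))$ to $I_0(x,y,w_1,\dots,w_{N-1})$. This equals $L$ by Corollary \ref{c-quiver}. Uniqueness follows from the lemma.

Write $T=T_++T_-$, where $T_-$ collects the negative powers of $q$. Then $\cT_{N-1}T_-=L-\cT_{N-1}T_+$ has no negative powers of $q$, so $T_-=0$ by the lemma. Finally $L$ and $\cT_{N-1}$ are symmetric in $p,q$, and by uniqueness so is $T$. $\square$

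\section{Weyl group symmetry}\label{s-4}

\subsection{The central reflection}
Let $g=0$, and let $\Lambda^i_1$ be a largest part of $\Lambda^i$ for each $i$. By homogeneity the index depends only on
\[
\zeta=\prod_ib^i_1,\qquad u^i_a=b^i_a/b^i_1\quad(a\geq2).
\]
We denote it by $I_\Lambda(\zeta,u)$. Put $k_i=N-\Lambda^i_1$.

\begin{thm}\label{t-3}
Let $\Lambda=(\Lambda^1,\dots,\Lambda^n)$ be admissible.

{\rm(i)} If $\sum k_i=2N$, then $I_\Lambda(\zeta,u)=I_\Lambda(\zeta^{-1},\zeta u)$.

{\rm(ii)} Let $\sum k_i=2N-1$ and $N\geq3$. Let $\tilde\Lambda$ be obtained by lowering each $\Lambda^i_1$ by one, and assume that it is admissible for $SU(N-1)$. Then
\[
I_\Lambda(\zeta,u)=I_{\tilde\Lambda}(\zeta^{-1},\zeta u)\,H(\zeta,1)
\prod_i\ \prod_{a\geq2:\,\Lambda^i_a=\Lambda^i_1}H(\zeta u^i_a,1).
\]
\end{thm}

We prove this in \ref{ss-proof3}. The substitution is the one by which Katz's middle convolution \cite{K} acts on eigenvalues of local monodromies. Part (ii) identifies indices for two different values of $N$, up to free hypermultiplets.

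Write each $\Lambda^i$ as a partition, with $\ell_i$ parts. Form the star-shaped graph with a center $0$ and legs $(i,1),\dots,(i,\ell_i-1)$. Attach to its vertices the dimensions and variables
\[
d_0=N,\quad d_{(i,a)}=N-\Lambda^i_1-\dots-\Lambda^i_a,\qquad
\xi_0=\zeta,\quad\xi_{(i,a)}=b^i_{a+1}/b^i_a .
\]
The relation on the fugacities becomes $\prod_v\xi_v^{d_v}=1$. A vertex $v$ is {\em balanced} if $2d_v$ is the sum of the neighboring dimensions. The reflection at $v$ inverts $\xi_v$ and multiplies the neighboring variables by $\xi_v$.

\begin{corollary}\label{c-weyl}
The index of an admissible sphere is invariant under the Weyl group generated by the reflections at the balanced vertices.
\end{corollary}

\begin{prf}
The vertex $(i,a)$ is balanced when $\Lambda^i_a=\Lambda^i_{a+1}$, and its reflection exchanges $b^i_a$ and $b^i_{a+1}$. The center is balanced when $\sum k_i=2N$, and its reflection is the substitution in Theorem \ref{t-3}.
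\end{prf}

\subsection{The exceptional cases}
Let $(c_1,\dots,c_n)$ be one of
\[
(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).
\]
Let $N=rc_n$, and let $\Lambda^i$ have $c_i$ equal parts. If $r>1$, replace the last part $r$ of $\Lambda^n$ by the two parts $r-1,1$. The last three families describe the rank $r$ Minahan--Nemeschansky theories \cite{MN}, with an additional free hypermultiplet if $r>1$; see \cite{BBT,GR}.

\begin{corollary}\label{c-E}
For every $r\geq1$ these data are admissible, and their indices are invariant under the Weyl groups of $D_4$, $E_6$, $E_7$, $E_8$, respectively. In particular the solution of \eqref{e-AS} is $W(E_6)$-invariant.
\end{corollary}

\begin{prf}
Before the replacement, the graph is the affine Dynkin diagram and all its vertices are balanced. After it, the vertices of the finite diagram are still balanced. So it remains to check \eqref{e-adm}.

For $c$ equal parts we have $\sum j_a(N/c-j_a)\leq j(N-j)/c$, with equality only if all $j_a=j/c$. Since $\sum1/c_i=n-2$, it is enough that $h_{\Lambda^n}(j)<j(N-j)/c_n$. For $r=1$ this is clear, as $h_{\Lambda^n}=0$.

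For $r>1$, let $j_*$ be the sum of the numbers $j_a$ assigned to the parts $r-1$ and $1$. These two parts contribute at most $j_*(r-j_*)$, with equality only if $j_*\in\{0,r\}$. Equality in both estimates would force $j=c_nj_*\in\{0,N\}$, which is excluded.
\end{prf}

\subsection{Proof of Theorem \ref{t-3}}\label{ss-proof3}
Let $\epsilon=0$ in case (i) and $\epsilon=1$ in case (ii).

We first treat hooks. For $k=(k_1,\dots,k_n)$ and tuples $z^i$ of length $k_i$, with $\zeta^N\prod z^i_j=1$, put
\[
F_N^k(\zeta,z)=\sum_\lambda\zeta^{|\lambda|}\,Q_\lambda^{-1}C_\lambda^{2-n}\prod_i\Psi_\lambda^{(k_i)}(z^i).
\]
We call $k$ admissible for $N$ if the punctures $(N-k_i,1^{k_i})$ are. We claim that
\begin{equation}\label{e-F}
F_N^k(\zeta,z)=H(\zeta,1)^\epsilon\,F^k_{N-\epsilon}(\zeta^{-1},\zeta z)
\end{equation}
whenever $\sum k_i=2N-\epsilon$, all $k_i\leq N-\epsilon$, and $k$ is admissible for $N$ and $N-\epsilon$.

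Apply $\cT_{k_i}$ to $z^i$ for each $i$. By \eqref{e-sep}, this maps $F^k_N$ to $F_N^{(1,\dots,1)}$, the index of the sphere with $2N-\epsilon$ simple punctures. The same holds with $N-\epsilon$ in place of $N$. The tail operators commute with $z\mapsto\zeta z$ and are injective by Lemma \ref{l-inj}. So \eqref{e-F} for any given $k$ is equivalent to \eqref{e-F} for $(1,\dots,1)$. It is therefore enough to check a single $k$.

Write $z=(x,y,w)$ and use Theorem \ref{t-1}(i). For $\epsilon=0$ take $k=(N,N-1,1)$. Both sides of \eqref{e-F} equal
\[
H(x,1)\,H(\zeta x,1)\,H(\zeta x,y^{-1}).
\]
For $\epsilon=1$ take $k=(N-1,N-1,1)$. Both sides equal
\[
H(\zeta,1)\,H(\zeta x,1)\,H(\zeta y,1)\,H(\zeta x,y^{-1}).
\]
This proves \eqref{e-F}.

Now let $\Lambda$ be as in the theorem, and put $m_i=\Lambda^i_1$. Breaking parts into ones does not increase $h_\Lambda$. So $k$ is admissible for $N$ and $N-\epsilon$, and \eqref{e-F} holds. Divide both sides by $\prod_i\prod_{j,l}\Gamma(tz^i_j/z^i_l)$. We wish to substitute for $z^i$ the strings with lengths $\Lambda^i_a$ and centers $u^i_a$, $a\geq2$.

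Consider the series in which, for each $p^iq^j$, only finitely many terms have order in $s$ below any given bound after the substitution. They form a ring, on which the substitution is a homomorphism. By \eqref{e-hook}, the remaining gamma factors involving $z$ are
\[
\Gamma\bigl(s^{m_i+1}(z^i_j)^{\pm1}\bigr)\ \text{ on the left},\qquad
\Gamma\bigl(s^{m_i+1-\epsilon}(\zeta z^i_j)^{\pm1}\bigr)\ \text{ on the right}.
\]
They lie in this ring, because the exponents of $s$ in the strings are at most $m_i-1$ in absolute value. The two sums over $\lambda$ also lie in it, and may be specialized term by term. Indeed, \eqref{e-ord} holds for each monomial separately, and the specialized data on both sides are admissible.

It remains to compare the gamma factors with \eqref{e-K}. If $z$ is a string of length $m'$ and center $u$, then
\[
\prod_j\Gamma(s^{m+1}z_j^{\pm1})=\prod_{r=0}^{m'-1}\Gamma(s^{m+m'-2r}u^{\pm1}).
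\]
For $m'\leq m$ this is the factor of \eqref{e-K} which couples the parts $m$ and $m'$. For $m'=m+1$ it is that factor times $H(u,1)$. The second case occurs only on the right, when $\epsilon=1$ and $\Lambda^i_a=m_i$, and it produces $H(\zeta u^i_a,1)$.

The factors of \eqref{e-K} with $a,c\geq2$ are still missing on both sides. They are unchanged by $u\mapsto\zeta u$, and multiplying by them gives the theorem. $\square$

\subsection{Remark}
Proposition \ref{p-glue} and Theorem \ref{t-1} cover the tubes that carry the full group $SU(N)$ and the collisions of a simple puncture with an arbitrary one. When two non-simple punctures collide, other gauge groups can appear, among them symplectic ones \cite{CD}. We have not derived the corresponding integral formulas for \eqref{e-index}.

\end{document}
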